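\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\IRS}{IRS}
\DeclareMathOperator{\Pic}{Pic}

\title{Invariant Random Subgroups and the Failure of\\ L\"uck Approximation in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
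\maketitle

\begin{abstract}
The main purpose of L\"uck's determinant conjecture is to make von Neumann ranks of integral matrices continuous under limits. We show that this continuity is false for invariant random subgroups (IRSs) of free groups: along a continuous path of IRSs $H_\lambda$, a fixed integral pencil $A-tB$ drops rank exactly at $t=\lambda$. The proof realizes the $L^2$ holomorphic sections on an infinite cover of a complex hyperbolic surface as the kernel of a group ring matrix. The same method gives two results about groups. The von Neumann rank over a hyperbolic group need not be Galois invariant, and the strong Atiyah conjecture over $\C$ fails for some hyperbolic groups.
\end{abstract}

\section{Introduction}

Let $G$ be a discrete group and $A$ an $m\times n$ matrix over $\C[G]$, viewed as an operator $\ell^2(G)^n\to\ell^2(G)^m$. Its \textbf{von Neumann rank} is
\[
\rk_G(A)=n-\dim_G\ker A .
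\]
For integral matrices these numbers compute the $L^2$-Betti numbers of covering spaces. The following statement is known as \textbf{L\"uck approximation}. It was posed for descending chains in \cite{Luck02}, and in this form in \cite{JZ}.

\begin{conjecture}\label{conj:approx}
Let $\Gamma$ be a finitely generated free group, and let $N_j\to N$ be a pointwise convergent sequence of normal subgroups. Then $\rk_{\Gamma/N_j}(A)\to\rk_{\Gamma/N}(A)$ for every matrix $A$ over $\Z[\Gamma]$.
\end{conjecture}

The spectral measures of $A^*A$ always converge weakly, so the only danger is that a definite amount of mass slides into $0$. The determinant conjecture would prevent this, because it bounds the mass of $(0,\varepsilon)$ by a constant multiple of $1/|\ln\varepsilon|$ \cite{Luck94,Schick}. This is how Conjecture~\ref{conj:approx} is proved for sofic quotients \cite{ES}. The determinant conjecture has now been disproved \cite{OAI}, as has the convergence of the determinants themselves \cite{Kam}. Neither result settles the convergence of ranks, for which any uniform bound tending to $0$ with $\varepsilon$ would suffice.

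Manzoor \cite{Man} proposed studying the determinant conjecture for \textbf{invariant random subgroups} (IRSs), which generalize normal subgroups, and showed that there it is strictly weaker than soficity. Each IRS $H$ of $\Gamma$ has a rank function $\rk_H$. By the argument above, $H\mapsto \rk_H(A)$ is continuous on the IRSs that satisfy the determinant conjecture. It remains to decide whether the conclusion survives without that hypothesis.

\begin{problem}\label{prob}
Is $H\mapsto\rk_H(A)$ continuous on $\IRS(\Gamma)$ for every matrix $A$ over $\Z[\Gamma]$?
\end{problem}

Our main result is a negative answer.

\begin{theorem}\label{thm:main}
There are a finitely generated free group $\Gamma$, self-adjoint matrices $A,B\in M_n(\Z[\Gamma])$, numbers $r\geq0$ and $\delta>0$, and a weak$^*$ continuous path $(H_\lambda)_{\lambda\in[0,1]}$ in $\IRS(\Gamma)$ such that, for all $t\in\C$,
\[
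\rk_{H_\lambda}(A-tB)=
\begin{cases}
r & t=\lambda,\\
r+\delta & t\neq\lambda .
\end{cases}
\]
\end{theorem}

Taking $t=0$ shows that $\rk_{H_\lambda}(A)$ jumps at $\lambda=0$. The theorem also shows that an integral pencil can drop rank at a transcendental parameter, which is impossible over a sofic group \cite{JZ}. Furthermore, no weaker spectral estimate can replace the determinant conjecture for IRSs.

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}[(i)]
\item Problem~\ref{prob} has a negative answer for every non-abelian finitely generated free group.
\item Let $\psi\colon(0,1)\to(0,\infty)$ be non-decreasing with $\psi(\varepsilon)\to0$ as $\varepsilon\to0$. For some IRS, the spectral measure of the matrix $A$ of Theorem~\ref{thm:main} gives $\{s: 0<|s|\leq\varepsilon\}$ mass at least $\psi(\varepsilon)$ for all small $\varepsilon$.
\end{enumerate}
\end{corollary}

Our subgroups are random, and we do not settle Conjecture~\ref{conj:approx} itself. The method does refute two related statements at the level of groups. The \textbf{independence conjecture} says that the rank of a matrix over $k[G]$ does not depend on the embedding of the field $k$ into $\C$. Jaikin-Zapirain proved it for sofic groups \cite{JZ}.

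\begin{theorem}\label{thm:galois}
There are a hyperbolic group $G$, a matrix $A$ over $\overline{\Q}[G]$ and $\sigma\in\operatorname{Gal}(\overline{\Q}/\Q)$ with $\rk_G(A)\neq\rk_G(A^\sigma)$.
\end{theorem}

In particular $G$ is not sofic. Non-sofic hyperbolic groups were obtained by different methods in \cite{ST}.

When the finite subgroups of $G$ have bounded order, let $\operatorname{lcm}(G)$ be the least common multiple of these orders. The \textbf{strong Atiyah conjecture} over $\C$ \cite[Chapter~10]{Luck02} predicts that $\operatorname{lcm}(G)\rk_G(A)\in\Z$ for all matrices $A$ over $\C[G]$. It holds for virtually cocompact special groups \cite{Schreve,JZ}, which include many hyperbolic groups.

\begin{theorem}\label{thm:atiyah}
There is a hyperbolic group that does not satisfy the strong Atiyah conjecture over $\C$.
\end{theorem}

All three proofs use an infinite cover of a projective surface in which the components of an ample curve lift to compact curves. Covers of this kind go back to a question of Nori \cite{Nori}; see also \cite{BK}. An $L^2$ holomorphic section on such a cover amounts to a finite amount of data on each lifted curve, subject to matching conditions where the curves cross. The space of sections is therefore the kernel of a group ring matrix. This is an $L^2$ form of the Enriques--Severi--Zariski lemma. Napier and Ramachandran \cite{NR} used $L^2$ sections near an ample curve in a related way.

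Kernels of this type have an unusual pair of properties: their elements can be multiplied pointwise, and the equations satisfied by the products have no finitely supported solutions. The second property lets us round any real number $\lambda$ to a bounded random \emph{integer} labelling, with an error that is invisible to products. That last step is modelled on Gromov's integration by parts against a bounded primitive \cite{Gro}. The fractional powers of line bundles used for Theorem~\ref{thm:atiyah} come from the same paper.

In Section~\ref{sec:irs} we reduce Theorem~\ref{thm:main} to the existence of such kernels. Section~\ref{sec:surfaces} constructs them and proves the three theorems. Section~\ref{sec:future} lists open problems.

\section{Invariant Random Subgroups}\label{sec:irs}

We first fix notation, following \cite[Section~2]{Man}.

\begin{definition}
An \textbf{invariant random subgroup} of a countable group $\Gamma$ is a conjugation-invariant Borel probability measure on the space of subgroups of $\Gamma$, a closed subset of $\{0,1\}^\Gamma$. The set $\IRS(\Gamma)$ of these measures carries the weak$^*$ topology. The \textbf{trace} of $H\in\IRS(\Gamma)$ is $\tau_H(w)=\mathbb{P}(w\in H)$.
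\end{definition}

Let $A$ be a matrix with $n$ columns over a tracial von Neumann algebra $(\mathcal M,\tau)$. We take spectral measures with respect to $\operatorname{Tr}_n\otimes\tau$, so they have total mass $n$. The \textbf{rank} $\rk A$ is the mass that the spectral measure of $A^*A$ gives to $(0,\infty)$. For the GNS algebra of $\tau_H$ we write $\rk_H$. If $H$ is the point mass at a normal subgroup $N$, then $\rk_H=\rk_{\Gamma/N}$. Spectral measures depend affinely and continuously on the trace, so $\rk_H(A)$ is affine and lower semicontinuous in $H$.

We will need to compute the rank of a compression to a kernel.

\begin{lemma}\label{lem:border}
Let $T\in M_d(\mathcal M)$, let $P$ be a matrix over $\mathcal M$ with $d$ columns, and let $\Pi$ be the projection onto $\ker P$. Then
\[
\rk\begin{pmatrix}T&P^*\\ P&0\end{pmatrix}=2\rk P+\rk(\Pi T\Pi).
\]
\end{lemma}

\begin{proof}
Over the algebra of affiliated operators there is a matrix $R$ with $RP=1-\Pi$. Since
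\[
T-\Pi T\Pi=(TR)P+P^*(R^*T\Pi),
\]
invertible row and column operations replace $T$ by $\Pi T\Pi$. The three blocks then have pairwise orthogonal initial spaces and pairwise orthogonal ranges.
\end{proof}

\subsection{Multiplicative pairs}

Let $G$ be a finitely generated group. Matrices over $\Z[G]$ act on vector-valued functions on $G$ through the right translations $\xi\mapsto\xi(\,\cdot\,\gamma)$. This action commutes with the left shift.

\begin{definition}\label{def:pair}
A \textbf{multiplicative pair} over $G$ consists of matrices $P$ and $S$ over $\Z[G]$, with $d$ and $e$ columns respectively, and a symmetric bilinear map $m\colon\Z^d\times\Z^d\to\Z^e$, extended $\C$-bilinearly and applied pointwise, such that:
\begin{enumerate}[label=(M\arabic*)]
\item if $x,y\in\ell^2(G;\C^d)$ and $Px=Py=0$, then $S\,m(x,y)=0$;
\item $m(x,x)\neq0$ for some $x\in\ell^2(G;\C^d)$ with $Px=0$;
\item $S$ is injective on finitely supported functions $G\to\Z^e$.
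\end{enumerate}
\end{definition}

Condition (M1) is an analogue of the multiplication property of error-correcting codes, as in \cite{DLZ}. In that language, (M3) says that the code defined by $S$ has infinite distance.

\begin{theorem}\label{thm:reduction}
If some finitely generated group admits a multiplicative pair, then Theorem~\ref{thm:main} holds.
\end{theorem}

Fix a multiplicative pair, and let $e'$ be the number of rows of $S$. The following lemma is the only place where (M3) is used.

\begin{lemma}\label{lem:round}
For each $\lambda\in[0,1]$ there is a shift-invariant random triple of functions
\[
b\colon G\to\{0,1\}^e,\qquad c\colon G\to\Z^e,\qquad v\colon G\to[-1,1]^{e'}
\]
such that the coordinates of $b$ are independent fair bits and
\begin{equation}\label{eq:round}
c=\lambda b-S^*v .
\end{equation}
The pairs $(b(g),c(g))$ lie in a finite set $\Omega$ independent of $\lambda$, and the law of $(b,c)$ on $\Omega^G$ is continuous in $\lambda$.
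\end{lemma}

\begin{proof}
Put $\T=\R/\Z$. The homomorphism $S^*\colon(\T^{e'})^G\to(\T^e)^G$ is Pontryagin dual to the injective map in (M3), so it is surjective. Sample $b$, and then sample $u$ from Haar measure on the coset
\[
\{u\in(\T^{e'})^G: S^*u=\lambda b \bmod 1\}
\]
of $\ker S^*$. Independently, let $\alpha\colon G\to[0,1]^{e'}$ have independent uniform coordinates. Lift each coordinate of $u$ to the corresponding interval $(\alpha_i(g)-1,\alpha_i(g)]$, and call the result $v$. Define $c$ by \eqref{eq:round}. Then $c$ is integer-valued and bounded by a constant depending only on $S$. The construction commutes with the shift.

For continuity, let $\xi\colon G\to\Z^{e'}$ be finitely supported. The annihilator of $\ker S^*$ is the image of $S$ on finitely supported integer functions. Hence
\[
\mathbb{E}\big[\exp(2\pi i\langle\xi,u\rangle)\mid b\big]=
\begin{cases}
\exp(2\pi i\lambda\langle\zeta,b\rangle)&\text{if }\xi=S\zeta\text{ for such a function }\zeta,\\
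0&\text{otherwise.}
\end{cases}
\]
So the law of $(b,u,\alpha)$ is continuous in $\lambda$. Each $c(g)$ is a continuous function of $(\lambda,b,u,\alpha)$, except where one of finitely many coordinates of $u-\alpha$ vanishes in $\T$. This exceptional set is null for every $\lambda$, and the continuous mapping theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
For $a\in\R^e$, let $T_a$ be the symmetric $d\times d$ matrix with $y^{\mathsf T}T_ax=a\cdot m(x,y)$. It is integral when $a$ is. For a bounded function $a\colon G\to\R^e$, we also write $T_a$ for the resulting block diagonal operator on $\ell^2(G;\C^d)$. Let $\Pi$ be the projection onto $\ker P$.

Fix $\lambda$ and take $(b,c,v)$ from Lemma~\ref{lem:round}. We work in the crossed product of shift-equivariant random operators on $\ell^2(G)$, with the faithful trace $\mathbb{E}\langle\,\cdot\,\delta_1,\delta_1\rangle$.

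Let $x,y\in\ker P$. As $P$ is real, $\bar y\in\ker P$. The function $\kappa=m(x,\bar y)$ is summable, and $S\kappa=0$ by (M1). Since $v$ is bounded, we may sum by parts:
\[
\langle T_{S^*v}\,x,y\rangle=\sum_{g}(S^*v)(g)\cdot\kappa(g)=\sum_g v(g)\cdot(S\kappa)(g)=0 .
\]
Therefore \eqref{eq:round} gives
\begin{equation}\label{eq:scalar}
\Pi T_c\Pi=\lambda\,\Pi T_b\Pi .
\end{equation}
Define $\delta$ by $2\delta=\rk(\Pi T_b\Pi)$. It depends only on the law of $b$, and so not on $\lambda$. For $x$ as in (M2), the number
\[
\langle T_bx,\bar x\rangle=\sum_g b(g)\cdot m(x(g),x(g))
\]
changes when a suitable single bit of $b$ is flipped. It is thus non-zero with probability at least $1/2$, and $\delta>0$.

We now record the labels as sign changes on a double cover, a device familiar from \cite{BCLV,Man}. Let $\Gamma$ be free on a finite generating set of $G$ together with symbols $t_\omega$ for $\omega\in\Omega$. Given $(b,c)$, let $\Gamma$ act on $G\times\{\pm\}$ as follows.
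\begin{itemize}
\item A generator $\gamma$ of $G$ sends $(g,\pm)$ to $(g\gamma^{-1},\pm)$.
\item The symbol $t_\omega$ changes the sign of $(g,\pm)$ if $(b(g),c(g))=\omega$, and fixes it otherwise.
\end{itemize}
Let $H_\lambda$ be the law of the stabilizer of $(1,+)$. The points $(g,+)$ and $(g,-)$ have the same stabilizer, and by shift invariance its law does not depend on $g$. For $w\in\Gamma$, the first coordinate of $w(1,+)$ is not random. Hence $H_\lambda$ is conjugation-invariant. Whether $w$ fixes $(1,+)$ depends on finitely many labels, so $H_\lambda$ is continuous in $\lambda$.

Lift $P$ to $\Z[\Gamma]$. Writing $\omega=(\omega_b,\omega_c)$ and $\theta_\omega=2-t_\omega-t_\omega^{-1}$, set
\[
A=\begin{pmatrix}\sum_\omega\theta_\omega T_{\omega_c}&P^*\\ P&0\end{pmatrix},
\qquad
B=\begin{pmatrix}\sum_\omega\theta_\omega T_{\omega_b}&0\\ 0&0\end{pmatrix}.
\]
Split $\ell^2(G\times\{\pm\})$ into even and odd functions. This gives two representations of $\Gamma$ in the crossed product, and $\tau_{H_\lambda}$ is the average of their traces. So $\rk_{H_\lambda}$ is the average of the two ranks. The upper left block of $A-tB$ acts as $0$ on even functions and as $4(T_c-tT_b)$ on odd functions. By Lemma~\ref{lem:border} and \eqref{eq:scalar},
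\[
\rk_{H_\lambda}(A-tB)=2\rk_GP+\tfrac12\rk\big((\lambda-t)\,\Pi T_b\Pi\big).
\]
This is the required formula, with $r=2\rk_GP$.
\end{proof}

\section{Complex Hyperbolic Surfaces}\label{sec:surfaces}

In this section we construct a multiplicative pair. The group will be a Dehn filling of a lattice acting on the unit ball $\mathbb{B}\subset\C^2$. We use three known results.

\begin{enumerate}[label=(F\arabic*)]
\item \cite[Sections~1 and~3]{MT}, see also \cite{KM}. Let $\Lambda_0$ be a torsion-free cocompact arithmetic lattice in $\mathrm{PU}(2,1)$ defined by a Hermitian form in three variables over a CM field. The totally geodesic discs orthogonal to rational positive vectors project to infinitely many distinct compact curves in $\Lambda_0\backslash\mathbb{B}$. The classes of these curves, divided by their volumes, converge to a K\"ahler class. In particular, all but finitely many of them are ample.
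\item \cite[Theorem~7.11]{Bow} and \cite[Theorem~1.1, Corollary~1.2]{Osin}. Let $\{\Phi_i\}$ be a finite malnormal family of quasiconvex subgroups of a hyperbolic group $\Lambda_0$. There is a finite set $\mathcal F\subset\Lambda_0\setminus\{1\}$ such that, for any $N_i\trianglelefteq\Phi_i$ avoiding $\mathcal F$, each $\Phi_i/N_i$ embeds in $\Lambda_0/\ncl{\bigcup_i N_i}$. This quotient is hyperbolic if every $\Phi_i/N_i$ is finite.
\item Algebraic excision \cite{PS}. For a single subgroup $\Phi$ as in (F2), the set $\mathcal F$ can be chosen so that the quotient map also induces an isomorphism $H^*(\Lambda_0/\ncl N,\Phi/N;\Z)\cong H^*(\Lambda_0,\Phi;\Z)$.
\end{enumerate}

\begin{proposition}\label{prop:surface}
There are an aspherical smooth projective surface $X$ with ample canonical bundle $K$, an ample reduced divisor $D=\sum_iD_i$ with smooth components, and a smooth connected curve $\Sigma\not\subset D$ of genus at least $2$, with the following properties. The surface, the curves $D_i$ and $\Sigma$, and all their intersection points are defined over a number field $k\subset\C$. Moreover, $\pi_1(X)$ has the quotients below, and every $\pi_1(D_i)$ has trivial image in each of them.
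\begin{enumerate}[(i)]
\item An infinite hyperbolic group $G_\infty$. Some line bundle $M$ on $X$ has $c_1(M)^2\neq0$ and has $c_1(M)$ pulled back from $H^2(G_\infty;\Z)$.
\item For each prime $\ell$, a hyperbolic group $G_\ell$ such that $\pi_1(\Sigma)\to G_\ell$ induces an embedding of $H_1(\Sigma;\Z/\ell)$.
\end{enumerate}
\end{proposition}

Theorem~\ref{thm:main} needs neither $\Sigma$ nor $M$.

\begin{proof}
Take $\Lambda_0$ as in (F1). The reflection $\iota$ in one of the discs of (F1) is rational, so $\Lambda_0\cap\iota\Lambda_0\iota$ has finite index in $\Lambda_0$. In the quotient of $\mathbb{B}$ by this subgroup, the image of the disc is a component of the fixed locus of a holomorphic involution, and hence is smooth.

After shrinking $\Lambda_0$, we may thus assume that $X_0=\Lambda_0\backslash\mathbb{B}$ contains a smooth totally geodesic curve $C'$. Such a curve has self-intersection half its Euler characteristic, which is negative. By (F1), $X_0$ also contains an ample totally geodesic curve $C$. Choose discs $\Delta,\Delta'$ over $C,C'$, with stabilizers $\Phi,\Phi'\leq\Lambda_0$.

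These subgroups act cocompactly on convex sets, so they are quasiconvex. A non-trivial element of $\Lambda_0$ that preserves two discs has its axis in both, and a real geodesic lies in only one totally geodesic complex disc. Hence $\{\Phi,\Phi'\}$ is malnormal. Choose $\mathcal F$ large enough for (F2) applied to $\{\Phi\}$ and to $\{\Phi,\Phi'\}$, and for (F3) applied to $\Phi$.

By residual finiteness there is a finite-index subgroup $\Lambda\trianglelefteq\Lambda_0$ that avoids $\mathcal F$ and lies in $\iota\Lambda_0\iota$, where $\iota$ is now the reflection in $\Delta$. Put $X=\Lambda\backslash\mathbb{B}$. Let $D$ be the preimage of $C$, and $\Sigma$ the image of $\Delta'$. The deck group of $X\to X_0$ permutes the components of $D$ transitively, and one of them is smooth, so all are. Their fundamental groups are $\Lambda_0$-conjugates of $N=\Phi\cap\Lambda$. The surface $X$ is rigid \cite{CV}, and the curves $D_i$ and $\Sigma$ have negative self-intersection. They are therefore all defined over $\overline{\Q}$, which gives $k$.

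Taking normal closures in $\Lambda_0$, set
\[
G_\infty=\Lambda/\ncl N,\qquad G_\ell=\Lambda/\ncl{N\cup N'_\ell},\qquad N'_\ell=\ker\big(\pi_1(\Sigma)\to H_1(\Sigma;\Z/\ell)\big).
\]
The subgroup $N'_\ell$ is characteristic in $\pi_1(\Sigma)=\Phi'\cap\Lambda$, so it is normal in $\Phi'$. Now (F2) gives (ii) and the hyperbolicity of $G_\infty$. Applied to $N$ and the trivial subgroup of $\Phi'$, it shows that $\pi_1(\Sigma)$ embeds in $G_\infty$. So $G_\infty$ is infinite.

Finally, the divisor $M_0=(C\cdot C)C'-(C\cdot C')C$ satisfies $M_0\cdot C=0$ and $M_0^2<0$. As $\Phi\backslash\Delta$ is the normalization of $C$, the class of $M_0$ in $H^2(\Lambda_0;\Z)$ restricts to zero on $\Phi$. It lifts to $H^2(\Lambda_0,\Phi;\Z)$, so by (F3) it is pulled back from $\Lambda_0/\ncl N$. Let $M$ be the pullback of $\mathcal O(M_0)$ to $X$.
\end{proof}

\subsection{Holomorphic sections as kernels}\label{sec:kernels}

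Let $G$ be one of the groups of Proposition~\ref{prop:surface}, and let $Y\to X$ be the connected cover with deck group $G$. An \textbf{equivariant line bundle} is a holomorphic line bundle $F$ on $Y$ with a lift of the action of $G$. For use in Section~\ref{sec:atiyah}, we also allow the action of a finite central extension of $G$. We identify line bundles on $X$ with their pullbacks.

The curvature of an invariant Hermitian metric on $F$ descends to $X$ and defines a class $c_1(F)\in H^{1,1}(X;\R)$. By the $\partial\bar\partial$-lemma, every real $(1,1)$-form in this class arises in this way. All invariant metrics on $F$, and on $Y$, are uniformly equivalent. So the space $H^0_{(2)}(F)$ of square-integrable holomorphic sections is well defined. Its elements are bounded, by the mean value inequality.

We use the following standard $L^2$ estimates on complete K\"ahler manifolds \cite[Chapters~VII and~VIII]{Dem}.

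\begin{lemma}\label{lem:L2}
\leavevmode
\begin{enumerate}[(i)]
\item If $-c_1(F)$ is a K\"ahler class, then $H^0_{(2)}(F)=0$, and every $\bar\partial$-closed $F$-valued $(0,1)$-form in $L^2$ is $\bar\partial$ of an $L^2$ section.
\item If $c_1(F)-c_1(K)$ is a K\"ahler class, then there are no non-zero $L^2$ harmonic $F$-valued forms of type $(0,1)$ or $(0,2)$.
\item Given a finite subset of $Y$, sections in $H^0_{(2)}(K^j)$ take arbitrary values on it once $j$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use minus the curvature of $F$ as the K\"ahler form. The Bochner--Kodaira--Nakano identity then bounds the $\bar\partial$-Laplacian on $(0,q)$-forms from below by $2-q$. For (ii), use the curvature of $F\otimes K^{-1}$, which gives the lower bound $q$. Part (iii) is H\"ormander's estimate, applied with a compactly supported weight that has logarithmic poles on the finite set.
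\end{proof}

Fix $\nu\geq1$, and let $Z\subset Y$ be the pullback of the divisor $\nu D$, regarded as a complex subspace. Choose a component $\widetilde D_i$ over each $D_i$. Since $\pi_1(D_i)$ dies in $G$, we have
\[
Z=\sum_{i}\sum_{g\in G}Z_{i,g},\qquad Z_{i,g}=\nu\cdot g\widetilde D_i,
\]
and each $Z_{i,g}$ maps isomorphically onto $\nu D_i$. By unique factorization of germs there is an exact sequence
\[
0\longrightarrow\mathcal O_Z\longrightarrow\bigoplus_{i,g}\mathcal O_{Z_{i,g}}\longrightarrow\mathcal T\longrightarrow0 .
\]
The cokernel $\mathcal T$ has finite-dimensional stalks and is supported at the points where two components meet. Tensoring with $F$ and taking sections gives a map
\[
\partial_F\colon\prod_{i,g}H^0(Z_{i,g},F)\longrightarrow\prod_{y}(\mathcal T\otimes F)_y
\]
with kernel $H^0(Z,F)$. On both sides the factors are finite-dimensional, and $G$ permutes them freely with finitely many orbits. We give them invariant inner products.

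When $F$ comes from a line bundle on $X$ defined over $k$, the map $\partial_F$ is a matrix over $k[G]$. To see this, choose a lift $\tilde p$ of each singular point $p$ of $D$. If $p\in D_i$, then $\tilde p\in\gamma_{p,i}\widetilde D_i$ for a unique $\gamma_{p,i}\in G$, and
\[
(\partial_F\xi)_p(g)=\sum_{i\,:\,p\in D_i}\partial_{p,i}\,\xi_i(g\gamma_{p,i}),\qquad \xi_i\colon G\to H^0(\nu D_i,F).
\]
Here the $\partial_{p,i}$ are the corresponding linear maps on $X$, and these are defined over $k$.

\begin{proposition}\label{prop:restrict}
Suppose that $\nu[D]-c_1(F)$ is a K\"ahler class. Then restriction to $Z$ is a bounded equivariant bijection from $H^0_{(2)}(F)$ onto the $\ell^2$-kernel of $\partial_F$.
\end{proposition}

\begin{proof}
Boundedness follows from the Cauchy estimates. Let $s_Z$ be the canonical section of $\mathcal O(Z)$.

\emph{Injectivity.} Suppose that $s\in H^0_{(2)}(F)$ vanishes on $Z$. Then $s/s_Z$ is a holomorphic section of $F(-Z)$. On a coordinate ball, division by $s_Z$ is continuous on the closed ideal that $s_Z$ generates, by the open mapping theorem. By cocompactness the resulting local estimates are uniform on $Y$. So $s/s_Z$ is in $L^2$, and it vanishes by Lemma~\ref{lem:L2}(i).

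\emph{Surjectivity.} Cover $X$ by finitely many small coordinate balls and choose a subordinate partition of unity. Lift these to a cover $\{U\}$ of $Y$ and a partition of unity $\{\varphi_U\}$.

Let $\xi$ lie in the $\ell^2$-kernel of $\partial_F$. Since $U$ is Stein, the section of $F$ that $\xi$ defines on $U\cap Z$ extends to some $s_U\in H^0(U,F)$. That section depends only on the finitely many coordinates $\xi_U$ of $\xi$ belonging to components that meet $U$. As $\xi_U$ ranges over a finite-dimensional space, we may choose $s_U$ linearly in $\xi_U$. We do so for one ball in each orbit and translate the choice to the others.

Finite-dimensionality and cocompactness now give a single constant $\beta$ with
\begin{align*}
|s_U|&\leq\beta\|\xi_U\| &&\text{on }\operatorname{supp}\varphi_U,\\
|(s_{U'}-s_U)/s_Z|&\leq\beta(\|\xi_U\|+\|\xi_{U'}\|)&&\text{on }\operatorname{supp}\varphi_U\cap\operatorname{supp}\varphi_{U'} .
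\end{align*}
The quotient in the second line is holomorphic on $U\cap U'$. The smooth section $s'=\sum_U\varphi_Us_U$ is therefore in $L^2$. It satisfies $\bar\partial s'=s_Z\,\alpha$, where
\[
\alpha|_U=\sum_{U'}\frac{s_{U'}-s_U}{s_Z}\,\bar\partial\varphi_{U'} .
\]
The $F(-Z)$-valued form $\alpha$ is smooth, $\bar\partial$-closed and in $L^2$. By Lemma~\ref{lem:L2}(i) we have $\alpha=\bar\partial f$ with $f\in L^2$, and $f$ is smooth by ellipticity. So $s=s'-s_Zf$ lies in $H^0_{(2)}(F)$. On each $U$, the quotient $(s-s_U)/s_Z$ is smooth and is holomorphic away from $Z$, hence holomorphic. Thus $s$ restricts to $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $G=G_\infty$. By Lemma~\ref{lem:L2}(iii), some positive power $L$ of $K$ has a non-zero section $s_0\in H^0_{(2)}(L)$. Choose $\nu$ so that $\nu[D]-4c_1(L)$ is ample. Then Proposition~\ref{prop:restrict} applies to $L$, $L^{\otimes2}$ and $L^{\otimes4}$.

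Let $V=\bigoplus_iH^0(\nu D_i,L)$ and $V'=\bigoplus_iH^0(\nu D_i,L^{\otimes2})$, taken over $k$. Let $m\colon V\times V\to V'$ be componentwise multiplication, and put
\[
P=\partial_L,\qquad S=\partial_{L^{\otimes 2}}.
\]
Regard all the spaces involved as $\Q$-vector spaces, choose bases, and multiply $P$, $S$ and $m$ by positive integers to clear denominators. After tensoring over $\Q$ with $\C$, everything splits as a direct sum over the embeddings $k\to\C$. The summand for the given embedding is the one in Proposition~\ref{prop:restrict}. We verify Definition~\ref{def:pair}.
\begin{itemize}
\item (M1): The equations $Px=0$ at a crossing point say that the germs of $x$ on the components through that point come from a single germ on the surface. This property is preserved by products. The statement concerns only finite-dimensional $k$-vector spaces and a $k$-bilinear map, so it persists under every embedding of $k$.
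\item (M2): Let $x$ be the restriction of $s_0$. Then $m(x,x)$ is a non-zero multiple of the restriction of $s_0^2\in H^0_{(2)}(L^{\otimes2})$. This restriction is non-zero by Proposition~\ref{prop:restrict}.
\item (M3): Let $\kappa\colon G\to V'$ be finitely supported with $S\kappa=0$. It is the restriction of some $s\in H^0_{(2)}(L^{\otimes2})$. Since $G$ is infinite, there is $g\in G$ such that $\kappa$ and $g\kappa$ have disjoint supports. The product $s\cdot gs\in H^0_{(2)}(L^{\otimes4})$ then vanishes on every $Z_{i,h}$, so it is zero. As $Y$ is connected, $s=0$. Hence $\kappa=0$.
\end{itemize}
Theorem~\ref{thm:reduction} now applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Embed $\Gamma$ as a normal subgroup of finite index in the free group $F_2$. Conjugating $H_\lambda$ by a uniformly random coset representative gives a continuous path $H'_\lambda$ in $\IRS(F_2)$. The rank $\rk_{H'_\lambda}(A)$ is the average of the $\rk_{H_\lambda}$-ranks of finitely many conjugates of $A$. Each of these is lower semicontinuous in $\lambda$, and one increases by $\delta$ when $\lambda$ leaves $0$. So the average is discontinuous at $0$. For free groups of higher rank, pull back along a surjection onto $F_2$.

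(ii) Let $\beta$ bound the norm of $B$ in all unitary representations, and let $\lambda>0$. The kernel of $A-\lambda B$ over $H_\lambda$ has dimension $n-r$, and its vectors satisfy $\|A\xi\|\leq\beta\lambda\|\xi\|$. So the spectral measure of $A$ gives $[-\beta\lambda,\beta\lambda]$ mass at least $n-r$. Its atom at $0$ has mass $n-r-\delta$, which leaves mass at least $\delta$ on $\{0<|s|\leq\beta\lambda\}$. Now average the $H_\lambda$ over a random $\lambda\in(0,1]$ chosen so that $\mathbb{P}(\beta\lambda\leq\varepsilon)\geq\psi(\varepsilon)/\delta$ for all small $\varepsilon$.
\end{proof}

\subsection{Galois conjugation}

The matrices $\partial_F$ above are defined over the same field $k$ for every cover $Y$. Their kernels, however, see the covers of $\Sigma$ that lie inside $Y$, and $\operatorname{Gal}(\overline{\Q}/k)$ acts non-trivially on the deck groups of these covers. This is the source of Theorem~\ref{thm:galois}.

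\begin{proof}[Proof of Theorem~\ref{thm:galois}]
Choose a prime $\ell$ such that $k$ contains no primitive $\ell$th root of unity. Then some $\sigma\in\operatorname{Gal}(\overline{\Q}/k)$ acts on the $\ell$th roots of unity by $\zeta\mapsto\zeta^a$ with $a\not\equiv0,1\pmod\ell$. Extend $\sigma$ to an automorphism of $\C$.

Take $G=G_\ell$. Let $\widetilde\Sigma\subset Y$ be a component over $\Sigma$, and let $J\cong H_1(\Sigma;\Z/\ell)$ be its stabilizer in $G$. A character $\chi$ of $J$ defines a flat line bundle $\eta_\chi$ on $\Sigma$. The map $\chi\mapsto\eta_\chi$ is an isomorphism onto $\Pic(\Sigma)[\ell]$. The automorphism $\sigma$ cannot act on this group as multiplication by $a$, since the Weil pairing is non-degenerate and Galois equivariant, and would then give $a^2\equiv a\pmod \ell$. So we may fix $\chi$ with
\begin{equation}\label{eq:weil}
\eta_\chi^{\,\sigma}\not\cong\eta_{\chi^a}.
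\end{equation}

As $D$ is ample, there is a point $p\in\Sigma\cap D$, say on $D_1$. Choose $\tilde p\in\widetilde\Sigma$ over $p$, and take $\widetilde D_1$ through $\tilde p$. By Lemma~\ref{lem:L2}(iii), there is a power $L$ of $K$ whose $L^2$ sections take arbitrary values on $J\tilde p$. Choose $\nu>\ell\deg(L|_\Sigma)$ large enough for Proposition~\ref{prop:restrict} to apply to $L$.

Let $R=L\otimes\mathcal O_{\Sigma,p}/\mathfrak m_p^\nu$ be the space of jets of sections of $L|_\Sigma$ at $p$. The restriction map $j\colon H^0(\nu D_1,L)\to R$ is defined over $k$. Call a holomorphic section $f$ of $L$ over $\widetilde\Sigma$ a \textbf{$\chi$-section} if $f(hy)=\chi(h)f(y)$ for all $h\in J$. These are the sections of $L\otimes\eta_\chi$ over $\Sigma$. Their jets at $\tilde p$ form a subspace $E_\chi\subset R$. It is defined over $\overline{\Q}$, because the finite cover $\widetilde\Sigma\to\Sigma$ is.

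Choose a linear map $\rho$ over $\overline{\Q}$ with kernel $E_\chi$, and set
\[
(\Psi_\chi\xi)(g)=\sum_{h\in J}\chi(h)^{-1}\,j\big(\xi_1(gh)\big),
\qquad
A=\begin{pmatrix}\partial_L\\ \rho\,\Psi_\chi\end{pmatrix}.
\]
Every $\xi$ in the $\ell^2$-kernel of $\partial_L$ is the restriction of some $s\in H^0_{(2)}(L)$. Then $(\Psi_\chi\xi)(g)$ is the jet at $\tilde p$ of the $\chi$-section
\[
y\longmapsto\sum_{h\in J}\chi(h)^{-1}s(ghy).
\]
Hence $\ker A=\ker\partial_L$.

The conjugate matrix $A^\sigma$ has blocks $\partial_L$ and $\rho^\sigma\Psi_{\chi^a}$, so $\ker A^\sigma\subset\ker\partial_L$. Suppose that $A$ and $A^\sigma$ have the same rank. Then this inclusion is an equality, because the trace is faithful.

Choose $s\in H^0_{(2)}(L)$ that is non-zero at $\tilde p$ and zero on the rest of $J\tilde p$. The $\chi^a$-section $f_2(y)=\sum_h\chi(h)^{-a}s(hy)$ is non-zero at $\tilde p$, and its jet lies in $\ker\rho^\sigma=\sigma(E_\chi)$. So this jet is the $\sigma$-conjugate of the jet of some $\chi$-section $f_1$.

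The powers $f_1^\ell$ and $f_2^\ell$ descend to sections of $L^{\otimes\ell}$ on $\Sigma$. The difference $(f_1^\ell)^\sigma-f_2^\ell$ vanishes at $p$ to order at least $\nu$. This exceeds the degree of $L^{\otimes\ell}|_\Sigma$, so the difference is zero. Therefore $\sigma(\operatorname{div}f_1)=\operatorname{div}f_2$ as divisors on $\Sigma$, and $L\otimes\eta_\chi^{\,\sigma}\cong L\otimes\eta_{\chi^a}$. This contradicts \eqref{eq:weil}.
\end{proof}

\subsection{The strong Atiyah conjecture for hyperbolic groups}\label{sec:atiyah}

We now apply Proposition~\ref{prop:restrict} to roots of the line bundle $M$. This needs the $L^2$-index theorem for projective actions \cite[Section~2.3]{Gro}; see also \cite[Theorem~6.10]{Wang}. Suppose that $F$ is equivariant for a central extension $\widehat G$ of $G$ by $\Z/q$. Then the $\widehat G$-index of the Dolbeault operator of $F$ on $Y$ is
\begin{equation}\label{eq:index}
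\frac1q\Big(\chi(\mathcal O_X)+\tfrac12\,c_1(F)\cdot\big(c_1(F)-c_1(K)\big)\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:atiyah}]
Take $G=G_\infty$, and let $M^\times$ be the complement of the zero section in $M$. Since $X$ is aspherical, $\pi_1(M^\times)$ is the central extension of $\pi_1(X)$ by $\Z$ with class $c_1(M)$. This class is pulled back from $G$. So for each $q\geq1$, the group $\pi_1(M^\times)$ surjects onto a central extension $\widehat G$ of $G$ by $\Z/q$, with the fibre loop mapping to a generator of $\Z/q$. The group $\widehat G$ is hyperbolic, and $\operatorname{lcm}(\widehat G)$ divides $q\operatorname{lcm}(G)$.

The $\widehat G$-cover of $M^\times$ is a principal $\C^\times$-bundle over $Y$. Fibrewise it is a $q$-fold cover of the pullback of $M^\times$. It therefore defines a $\widehat G$-equivariant line bundle $M^{1/q}$ with $c_1(M^{1/q})=c_1(M)/q$.

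Put $F=K^{2}\otimes M^{1/q}$. For large $q$ the class $c_1(F)-c_1(K)$ is K\"ahler. By Lemma~\ref{lem:L2}(ii) and \eqref{eq:index},
\[
\dim_{\widehat G}H^0_{(2)}(F)=\frac{h(1/q)}{q},
\qquad
h(t)=\chi(\mathcal O_X)+\tfrac12\,(2K+tM)\cdot(K+tM).
\]

This number is the kernel dimension of a matrix over $\C[\widehat G]$. Indeed, $\Z/q$ acts on $F$ by a character. Let $\epsilon\in\C[\widehat G]$ be the corresponding central idempotent. The $\ell^2$ source and target of $\partial_F$ are finite sums of copies of $\epsilon\,\ell^2(\widehat G)$, and $\partial_F$ is a matrix over $\epsilon\,\C[\widehat G]$. Adjoining the equations $(1-\epsilon)\xi=0$ gives a matrix over $\C[\widehat G]$ with the same kernel. For large $\nu$, Proposition~\ref{prop:restrict} and polar decomposition identify this kernel with $H^0_{(2)}(F)$ as a Hilbert $\widehat G$-module.

The strong Atiyah conjecture for $\widehat G$ would thus give $\operatorname{lcm}(G)\,h(1/q)\in\Z$. But $h(0)=\chi(X,K^2)$ is an integer, and the polynomial $h$ is non-constant because $c_1(M)^2\neq0$. So for all large $q$,
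\[
0<|h(1/q)-h(0)|<\frac1{\operatorname{lcm}(G)},
\]
and the conjecture fails for $\widehat G$.
\end{proof}

\section{Future Directions}\label{sec:future}

The main remaining question is Conjecture~\ref{conj:approx} for normal subgroups. The usual way to turn a random labelling into a group is to realize its law as Haar measure on a compact abelian group. Our labels come instead from a coset of such a group. Replacing the coset by the closed subgroup that it generates makes the parameter $\lambda$ random, and the spectral mass then no longer concentrates near $0$. A new idea seems to be needed here.

In Theorem~\ref{thm:main}, the number $\lambda$ is an eigenvalue of a pencil. We do not know whether a transcendental number can be an ordinary eigenvalue of an integral matrix over an IRS.

The groups in Theorems~\ref{thm:galois} and~\ref{thm:atiyah} have torsion, and both proofs use it. It would be interesting to know whether either phenomenon occurs for torsion-free hyperbolic groups, and whether the matrix in Theorem~\ref{thm:atiyah} can be taken integral.

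\end{document}
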